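\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage,hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{Sharp Degree Bounds for Reconstruction on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Low-degree polynomials of the leaves cannot estimate the root of a broadcast process on a $d$-ary tree strictly below the Kesten--Stigum threshold $d\lambda^2=1$. Koehler and Mossel proved this for $\lambda=0$. Huang and Mossel proved it for all $d\lambda^2<1$, up to degree $N^c$, where $N$ is the number of leaves and $c>0$ is unspecified.

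We study how the correlation with the root depends on the degree. (1) For every ergodic chain with $0<d\lambda^2<1$, degree $D$ improves on degree $1$ by at most a factor $D^{O(1)}$, at every depth. This gives the optimal decay rate for all subpolynomial degrees. The same inequality holds \emph{at} the threshold when the leading nontrivial eigenvalues are semisimple, for instance for reversible chains. (2) For the ferromagnetic Potts model with $q\ge5$ states, we determine the optimal correlation at the threshold up to constants, for every degree: its square is of order $\min(1,D^\beta/\log N)$, where $\binom{2\beta}{\beta}=(q-2)/2$. When $d\lambda^2=1-\eta$ with $\eta>0$ small, the degree that is necessary and sufficient is $N^{\eta/(\beta\log d)+O(\eta^2)}$.
\end{abstract}

\section{Introduction}
A common way to gauge the difficulty of an inference problem is to ask for the least degree of a polynomial that solves it \cite{SW}. In the reconstruction problem on trees, a label travels from the root to the $N$ leaves through independent copies of a noisy channel, and we wish to estimate it from the leaves. Let $d$ be the arity and $\lambda$ the modulus of the second eigenvalue of the channel. When $d\lambda^2>1$, degree one is enough \cite{KS,MP}. When $d\lambda^2<1$, reconstruction may still be possible \cite{Mos,Sly}, and Belief Propagation then achieves it in linear time.

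Koehler and Mossel \cite{KM} showed that if $\lambda=0$, then polynomials of degree $N^c$ are uncorrelated with the root, and they asked what happens for other chains. Huang and Mossel proved that the correlation vanishes whenever $d\lambda^2<1$, first for degree $c\log N$ \cite{HM1} and then for degree $N^c$ \cite{HM2}. These theorems do not determine the rate at which the correlation vanishes or the correct exponent $c$, and they do not apply when $d\lambda^2=1$.

In this paper we find the rate for all chains with $0<d\lambda^2<1$, and we extend the lower bound to the threshold. For Potts and asymmetric binary channels, we find the exact degree exponent at the threshold and its asymptotics just below it.

\subsection{Preliminaries}
\paragraph{Markov processes on trees.} Fix $d,q\ge2$ and an ergodic transition matrix $M$ on $[q]$ with stationary law $\pi$. Entries of $M$ may vanish. The complete $d$-ary tree of depth $\ell$ has root $\rho$ and a set $L$ of $N=d^\ell$ leaves. We draw $X_\rho\sim\pi$, and each child of a vertex labeled $x$ independently receives a label from row $x$ of $M$.

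Let $H\subset L^2(\pi)$ be the space of mean-zero functions, let $\lambda$ be the spectral radius of $M$ on $H$, and put
\[ \theta:=d\lambda^2 . \]
We call $M$ \emph{semisimple} if its eigenvalues of modulus $\lambda$ have no Jordan block of size larger than one. Every diagonalizable chain, and so every reversible chain, is semisimple.

\paragraph{Low-degree polynomials.} A function of the leaves has (Efron--Stein) \emph{degree} at most $D$ if it is a sum of functions of at most $D$ leaves each.
\begin{defn}[cf.\ \cite{SW,KM}]
The degree-$D$ maximum correlation at depth $\ell$ is
\[ \Corr_{\le D}(\ell):=\max\big\{\E[\varphi(X_\rho)f(X_L)]:\ \varphi\in H,\ \|\varphi\|_\pi=1,\ \deg f\le D,\ \E f(X_L)^2=1\big\}. \]
\end{defn}
\noindent This bounds the correlation with each centered indicator of the root label, which is the quantity used in \cite{KM}.

\subsection{Our Results}
\paragraph{Results for general chains.} The strongest earlier bound is \cite{HM2}: if $\theta<1$, there is $c=c(M,d)>0$ with $\Corr_{\le D}(\ell)^2\le e^{-c\ell}$ for $D\le e^{c\ell}$. We compare degree $D$ directly with degree one.

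\begin{theorem}[Theorems~\ref{thm:below} and~\ref{thm:at} below]\label{thm:general}
Suppose that $0<\theta<1$, or that $\theta=1$ and $M$ is semisimple. There is $C=C(M,d)$ such that for all $D,\ell\ge1$,
\[ \Corr_{\le1}(\ell)\le\Corr_{\le D}(\ell)\le D^{C}\,\Corr_{\le1}(\ell). \]
If $\theta=1$ and $M$ is any ergodic chain, then $\Corr_{\le D}(\ell)\to0$ for each fixed $D$.
\end{theorem}

Degree one can be computed exactly (Lemma~\ref{lem:linear}). Below the threshold, it follows that $\Corr_{\le D}(\ell)^2=\theta^{(1+o(1))\ell}$ for every $1\le D=N^{o(1)}$. At the threshold, for semisimple $M$, it follows that polynomials of degree $(\log N)^c$ fail. The case $\lambda=0$ of \cite{KM} has to be excluded from the inequality, since there $\Corr_{\le1}(\ell)=0$ for large $\ell$.

\paragraph{Results for Potts and binary channels.} Now let $M=\lambda I+(1-\lambda)\mathbf 1\pi^T$ with $\lambda>0$, in one of two cases:
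\begin{equation}\label{eq:cases}
\pi\text{ uniform},\ q\ge5,\quad \gamma:=\frac{q-2}{2};
\qquad\text{or}\qquad
q=2,\ \pi_1\pi_2<\frac16,\quad \gamma:=\frac1{2\pi_1\pi_2}-2 .
\end{equation}
In both cases $\gamma>1$. Let $\beta>0$ be the unique solution of $\Gamma(2\beta+1)/\Gamma(\beta+1)^2=\gamma$.

\begin{theorem}[Theorems~\ref{thm:upper} and~\ref{thm:lower} below]\label{thm:potts}
There are $c,C,\eta_0>0$, depending only on $d$ and $\pi$, such that if $\theta=1-\eta$ with $0\le\eta\le\eta_0$, then for all $D,\ell\ge1$,
\[ c\min\big\{1,\ D^{\beta-C\eta}\,\Corr_{\le1}(\ell)^2\big\}\ \le\ \Corr_{\le D}(\ell)^2\ \le\ C\,D^{\beta+C\eta}\,\Corr_{\le1}(\ell)^2 . \]
Here $\Corr_{\le1}(\ell)^2=\theta^\ell\big/\big(1+(1-1/d)\sum_{s=1}^{\ell}\theta^s\big)$.
\end{theorem}

\begin{corollary}
In the same setting:
\begin{enumerate}
\item If $\eta=0$, then $\Corr_{\le D}(\ell)^2\asymp\min\{1,D^\beta/\log N\}$. So the correlation tends to zero if and only if $D=o((\log N)^{1/\beta})$.
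\item If $\eta>0$ is small, put $\alpha_\pm=\log(1/\theta)/((\beta\mp C\eta)\log d)$. Degree $N^{\alpha}$ has vanishing correlation for $\alpha<\alpha_-$, and correlation bounded away from zero for $\alpha\ge\alpha_+$. Both $\alpha_-$ and $\alpha_+$ equal $\eta/(\beta\log d)+O(\eta^2)$.
\end{enumerate}
\end{corollary}

For the Potts model, $\beta\approx0.70$ when $q=5$, $\beta=1$ when $q=6$, and $\beta=2$ when $q=14$. So at the threshold, the customary degree $O(\log N)$ fails for $q=5$ and succeeds for every $q\ge6$, although reconstruction is possible in all of these cases.

\begin{remark}[Tightness]
By Theorem~\ref{thm:potts}, the polynomial factor in Theorem~\ref{thm:general} is necessary. Its exponent cannot be universal, because $\beta\to\infty$ as $q\to\infty$.
\end{remark}

\subsection{Further Discussion}
\paragraph{Related work: low-degree lower bounds.} We take three ideas from Huang and Mossel \cite{HM2}: measuring how much the inner product of two polynomials depends on the root label (our $\eps_h(D)$), bounding such forms on tensor products, and inducting by doubling the degree. The first step in the proof of Theorem~\ref{thm:below} recovers their theorem on regular trees. Their theorem also covers irregular trees, which we do not consider. The new ingredients here are a halving inequality that remains valid at $\theta=1$, a second-order recursion whose error is uniform in the degree, and the solution of that recursion.

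\paragraph{Related work: moment recursions.} Second-order expansions for the unrestricted posterior were developed by Borgs, Chayes, Mossel and Roch \cite{BCMR} and by Sly \cite{Sly}, who used one to prove reconstruction below the threshold for $q\ge5$. Liu and Ning \cite{LN} found the corresponding condition for binary channels. Without the degree constraint, our recursion \eqref{eq:rec} reduces to Sly's, with its coefficient $q-4$. The identity \eqref{eq:resolvent} is an operator version of the scalar identity he starts from.

\paragraph{Open Problem.} We do not determine the degree exponent far below the threshold, or for general chains. At the threshold, one case of Theorem~\ref{thm:general} remains qualitative.
\begin{question}
If $\theta=1$ and $M$ is not semisimple, do polynomials of degree $(\log N)^c$ still fail for some $c>0$?
\end{question}

\section{Technical Overview}
This section is informal, and the proofs do not rely on it. Write $y_h(D)$ for the squared degree-$D$ correlation at depth $h$.

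\paragraph{Halving the degree.} Cut the tree $t$ levels below the root. A monomial of degree $D$ has degree above $D/2$ in at most one subtree. Suppose that degree $D/2$ says almost nothing about the root of a subtree. Then a degree-$D$ polynomial is, on average, almost \emph{linear} in the labels on the cut. Linear functions lose the root when $\theta\le1$, so $y_{h+t}(D)$ is below any desired constant for suitable $t$.

\paragraph{Sharp decay (Theorem~\ref{thm:general}).} Once $y_h(D)$ is small, we expand the optimal polynomial around the law under which the subtrees are independent. To first order the correlation evolves as it does in degree one, which gives the rate below the threshold. At the threshold the second order decides. It consists of a loss of order $y_h(D)^2$, because siblings are correlated, and a gain of order at most $y_h(D)y_h(D/2)$, from multiplying the estimates of two siblings. So doubling the degree gains only a constant factor.

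\paragraph{The exponent (Theorem~\ref{thm:potts}).} For the channels \eqref{eq:cases} both terms can be computed. View $i\mapsto y_h(i)/y_h(D)$ as the distribution function of a random degree. The ratio of gain to loss is $\gamma$ times the probability that two independent such degrees sum to at most $D$. For the profile $(i/D)^s$, this probability tends to $\Gamma(s+1)^2/\Gamma(2s+1)$, so the two terms balance at $s=\beta$. We make this rigorous by trapping $1/y_h(D)$ between two explicit barriers.

\section{Organization}
Section~\ref{sec:general} develops the one-step expansion and the halving inequality, and proves Theorem~\ref{thm:general}. Section~\ref{sec:potts} specializes the expansion and proves Theorem~\ref{thm:potts}. No result from the cited papers is used in the proofs.

\section{General Chains: Failure of Low-Degree Polynomials}\label{sec:general}
Assume $0<\theta\le1$. The constants $c,C>0$ and those in $O(\cdot)$ may change from line to line. They depend only on $M$ and $d$, and on $t$ when it appears as a subscript. \emph{They never depend on the depth or the degree.} As a degree, $D/2$ means $\lfloor D/2\rfloor$.

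\subsection{Setting and notation}
Let $M^*$ be the adjoint of $M$ in $L^2(\pi)$. If $M$ is semisimple, put $\mu=\lambda$. Otherwise take $\mu$ slightly larger than $\lambda$. In either case we arrange that $\mu\le3/4$, and that $d\mu^2<\sqrt\theta$ if $\theta<1$. The norm $|\varphi|:=\sup_{t\ge0}\mu^{-t}\|(M^*)^t\varphi\|_\pi$ on $H$ satisfies $|M^*\varphi|\le\mu|\varphi|$.

Fix a depth $h$ and a degree $D$. Let $V_i$ be the space of polynomials of degree at most $i$, modulo null functions, with inner product $\ip fg=\E[fg]$. Let $V^{=i}=V_i\ominus V_{i-1}$, and let $f^{=i}$ be the component of $f$ in $V^{=i}$. For $\varphi,\chi\in H$ and $f\in V_D$, define
\[ a_i\varphi:=\text{the projection of }\varphi(X_\rho)\text{ onto }V_i,\qquad A_\chi f:=\text{the projection of }\chi(X_\rho)f\text{ onto }V_D . \]
We abbreviate $a=a_D$. The operator $A_\chi$ is self-adjoint, and $A_\chi1=a\chi$ has mean zero. Put
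\[ y_h(D):=\max_{|\varphi|\le1}\|a\varphi\|^2,\qquad \eps_h(D):=\max_{|\chi|\le1}\|A_\chi\|_{\rm op}. \]
Then $y_h(D)\asymp\Corr_{\le D}(h)^2$, $y_h(D)\le\eps_h(D)^2\le C$, and $\eps_h(0)=0$. We often write just $y$ and $\eps$.

Both quantities are nondecreasing in $D$ and \emph{nonincreasing in $h$}. For the latter, realize each label at depth $h+1$ as a function of its parent's label and an independent seed. Given the seeds, a polynomial of degree at most $D$ in level $h+1$ is one in level $h$. Apply the depth-$h$ bound and average over the seeds.

\paragraph{Tensor products.} In the tree of depth $h+t$, let $\sigma=(\sigma_1,\dots,\sigma_n)$ be the labels at depth $t$, where $n=d^t$. The subscript $\ot$ refers to the inner product obtained by drawing $\sigma$ from $\pi^{\ot n}$ instead. Under it, the polynomials of degree at most $i\le D$ form the orthogonal sum
\[ U_i=\bigoplus_{i_1+\dots+i_n\le i}V^{=i_1}\ot\dots\ot V^{=i_n}\ \subset\ V_D^{\ot n}. \]
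We write $T_{[j]}$ for an operator $T$ acting in slot $j$, and $g_{[j]}$ for the tensor with $g$ in slot $j$ and $1$ elsewhere. For $x\in[q]$ let $e_x=\mathbf 1_x/\pi_x-1\in H$ and $\Gamma_x=I+A_{e_x}$. Then $\E[fg\mid X_\rho=x]=\ip f{\Gamma_xg}$ on $V_D$, and $\sum_x\pi_x\Gamma_x=I$. The subtrees are independent given $\sigma$, so
\begin{equation}\label{eq:tensor}
\E[fg\mid\sigma]=\ip f{(\Gamma_{\sigma_1}\ot\dots\ot\Gamma_{\sigma_n})g}_\ot\qquad(f,g\in V_D^{\ot n}).
\end{equation}

\paragraph{One level.} Take $t=1$, and put $k_x=M^*e_x$ and $B_x=A_{k_x}$. Then $\sum_{x'}M_{xx'}\Gamma_{x'}=I+B_x$. Hence for $\psi:[q]\to\mathbb R$,
\[ \E[\psi(X_\rho)fg]=\ip f{G_\psi g}_\ot,\qquad G_\psi:=\sum_x\pi_x\psi(x)(I+B_x)^{\ot d}. \]
We have $\sum_x\pi_xk_x=0$, and $\sum_x\pi_x\chi(x)k_x=M^*\chi$ for $\chi\in H$. Therefore
\begin{equation}\label{eq:G}
G_1=I+R_1,\quad G_\chi=\sum_j(A_{M^*\chi})_{[j]}+R_\chi,\quad\text{where}\quad R_\psi:=\sum_x\pi_x\psi(x)\sum_{\substack{S\subset[d]\\|S|\ge2}}\prod_{j\in S}(B_x)_{[j]}.
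\end{equation}
Applying $B_x$ to a slot that contains $1$ gives a factor $\|ak_x\|\le C\sqrt y$. So for $g\in V_D$ and $|\chi|\le1$,
\begin{equation}\label{eq:single}
\|R_1g_{[j]}\|_\ot\le C\sqrt y\,\|g\|,\qquad \|G_\chi g_{[j]}-(A_{M^*\chi}g)_{[j]}\|_\ot\le C\sqrt y\,\|g\| .
\end{equation}
The mean of $A_{M^*\chi}g$ is $\ip{aM^*\chi}g$, which is also $O(\sqrt y\|g\|)$.

\subsection{Degree one}
\begin{lemma}\label{lem:linear}
Let $\tilde M=\sqrt d\,M|_H$. Then
\begin{equation}\label{eq:linear}
\Corr_{\le1}(\ell)^2=\max_{0\ne g\in H}\frac{\|\tilde M^\ell g\|_\pi^2}{\|g\|_\pi^2+(1-1/d)\sum_{s=1}^\ell\|\tilde M^sg\|_\pi^2}.
\end{equation}
This is of order $\|\tilde M^\ell\|^2$ if $\theta<1$, and of order $1/\ell$ if $\theta=1$. In both cases $\eps_\ell(1)\to0$.
\end{lemma}
\begin{proof}
The projection $a_1\varphi$ is invariant under automorphisms of the tree, so it has the form $\sum_{u\in L}g(X_u)$ with $g\in H$. Two leaves that meet $s$ levels up contribute covariance $\|M^sg\|_\pi^2$, and each leaf has $(d-1)d^{s-1}$ such partners. The conditional mean given the root is $d^\ell M^\ell g$. This proves \eqref{eq:linear}. If $\theta<1$, the denominator is of order $\|g\|_\pi^2$.

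Let $\theta=1$. The maximum is unchanged if $g$ may be complex, and an eigenvector gives the lower bound $1/(\ell+1)$. For the upper bound let $m=\lfloor\ell/q\rfloor\ge1$. For each eigenvalue $z$ of $\tilde M$, the polynomial $X^m-\frac1m\sum_{s<m}z^{m-s}X^s$ vanishes at $z$. Its lower coefficients have $\ell_1$ norm at most $1$ and $\ell_2$ norm at most $m^{-1/2}$. By Cayley--Hamilton, the product of these $q-1$ polynomials annihilates $\tilde M$. Multiplying by a power of $\tilde M$ gives $\tilde M^\ell=\sum_{s<\ell}\alpha_s\tilde M^s$ with $\|\alpha\|_2\le2^qm^{-1/2}$. By Cauchy--Schwarz, \eqref{eq:linear} is at most $C/\ell$.

Finally, a degree-one polynomial at depth $h+1$ is $f=f_0+\sum_j(f_j)_{[j]}$, with $f_0$ constant and $f_j\in V^{=1}$. By \eqref{eq:single}, $|\ip f{G_\chi f}_\ot|\le(\mu\eps+C\sqrt y)\|f\|_\ot^2$ and $\|f\|^2\ge(1-C\sqrt y)\|f\|_\ot^2$. So $\eps_{h+1}(1)\le\mu\eps_h(1)+C\sqrt{y_h(1)}$, which forces $\eps_h(1)\to0$.
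\end{proof}

\subsection{A one-step expansion}
The expansion requires that, for $t=1$ and some constant $c_0>0$,
\begin{equation}\label{eq:coercive}
\|f\|^2\ge c_0\|f\|_\ot^2\qquad\text{for all }f\in U_D.
\end{equation}
If all entries of $M$ are at least $m>0$, this holds with $c_0=m^d$. For any $M$, it holds with $c_0=1/2$ once $\eps_h(D)$ is below a small constant, since $\|R_1\|_{\rm op}\le C\eps^2$. The errors are measured by
\[ w:=\max\|A_\chi a_i\varphi\|,\qquad\tau:=\max|\ip{a_i\varphi}{A_\chi a_j\psi}|, \]
where the maxima are over $i,j\le D$ and $|\varphi|,|\chi|,|\psi|\le1$. Note that $w\le C\sqrt y$ and $\tau\le w\sqrt y$. Primes denote the same objects at depth $h+1$.

\begin{lemma}\label{lem:step}
Assume \eqref{eq:coercive}. For $|\varphi|\le1$ and $v=aM^*\varphi$, we have
\begin{equation}\label{eq:first}
\|a'\varphi\|\le\sqrt d\,\|v\|+Cy,\qquad w'\le\sqrt d\,\mu^2w+Cy,\qquad\tau'\le d\mu^3\tau+Cy(w+y),
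\end{equation}
and
\begin{multline}\label{eq:second}
\|a'\varphi\|^2=d\|v\|^2-d(d-1)\sum_x\pi_x\ip{ak_x}v^2\\
+\binom d2\sum_{i+j\le D}\Big\|\sum_x\pi_x\varphi(x)\,(ak_x)^{=i}\ot(ak_x)^{=j}\Big\|_\ot^2+O(y\tau+yw^2+y^3).
\end{multline}
\end{lemma}
\begin{proof}
Errors in vectors are measured in $\|\cdot\|_\ot$. Let $P$ be the $\ot$-orthogonal projection onto $U_D$. On $U_D$ put $E=PR_1P$ and $G=I+E$, so that $c_0I\preceq G\preceq CI$. By the definition of the projections at depth $h+1$,
\[ A'_\chi f=G^{-1}PG_\chi f,\qquad\|A'_\chi f\|=\|G^{-1/2}PG_\chi f\|_\ot,\qquad a'\varphi=G^{-1}b,\quad b:=PG_\varphi1 . \]

\emph{First order.} Write $g^\oplus=\sum_jg_{[j]}$. If $g\in V_D$ has mean zero and $\|g\|\le C\sqrt y$, then $Eg^\oplus=O(y)$ by \eqref{eq:single}. Since $G^{-1}=I-G^{-1}E$,
\begin{equation}\label{eq:invert}
G^{-1}g^\oplus=g^\oplus+O(y),\qquad\text{and hence}\qquad\|G^{-1/2}g^\oplus\|_\ot\le\sqrt d\,\|g\|+Cy .
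\end{equation}
We have $G_\varphi1=\sum_x\pi_x\varphi(x)(1+ak_x)^{\ot d}=v^\oplus+O(y)$, which gives the first bound in \eqref{eq:first}. The same argument on $U_i$ in place of $U_D$ shows that
\[ a_i'\varphi=g^\oplus+O(y),\qquad g:=a_iM^*\varphi . \]
By \eqref{eq:single}, $G_\chi a'_i\varphi=(A_{M^*\chi}g)^\oplus+O(y)$. The function $A_{M^*\chi}g$ has mean $O(y)$ and norm at most $\mu^2w$. Centering it and applying \eqref{eq:invert} gives the bound on $w'$.

Let $\tilde g=a_jM^*\psi$. Both $G_\chi g^\oplus$ and $G_\chi\tilde g^\oplus$ are $O(w+y)$, so $\ip{a'_i\varphi}{G_\chi a'_j\psi}_\ot$ is within $O(y(w+y))$ of
\[ \ip{g^\oplus}{G_\chi\tilde g^\oplus}_\ot=d\ip g{A_{M^*\chi}\tilde g}+d(d-1)\sum_x\pi_x\chi(x)\ip g{ak_x}\ip{ak_x}{\tilde g}. \]
This has absolute value at most $d\mu^3\tau+Cy^2$, which gives the bound on $\tau'$.

\emph{Second order.} The identity $G^{-1}=I-E+EG^{-1}E$ gives
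\begin{equation}\label{eq:resolvent}
\|a'\varphi\|^2=\ip b{G^{-1}b}_\ot=\|b\|_\ot^2-\ip b{R_1b}_\ot+O(\|R_1b\|_\ot^2).
\end{equation}
Split $b=b_1+b_2+b_3$ into the orthogonal parts with one, two, and at least three nonconstant slots. Then $b_1=v^\oplus$, $b_2=O(y)$ and $b_3=O(y^{3/2})$. The three main terms of \eqref{eq:second} are exactly $\|b_1\|_\ot^2$, $-\ip{b_1}{R_1b_1}_\ot$ and $\|b_2\|_\ot^2$. It remains to bound the other terms. Put $\Delta=w\sqrt y+y^{3/2}$.

The vector $b_2$ is a bounded linear combination of tensors that equal $1$ outside two slots $j,k$, and in those slots equal
\begin{equation}\label{eq:pair}
\sum_{m\le D}a_{D-m}k_x\ot(ak_x)^{=m}.
\end{equation}
This tensor is symmetric, and its second factors are mutually orthogonal. So applying $B_{x'}$ in either of the two slots gives norm at most $Cw\sqrt y$. Applying it in any other slot gives norm at most $Cy^{3/2}$. Thus $(B_{x'})_{[i]}b_2=O(\Delta)$ for every $i$ and $x'$.

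Each product in $R_1$ has at least two commuting self-adjoint factors. Hence $R_1b_2=O(\Delta)$, and, moving one factor to the left, $\ip{b_2}{R_1b_2}_\ot=O(\Delta^2)$. The product over $S$ applied to $v_{[i]}$ is $O(w\sqrt y)$ if $i\in S$, and $O(y^{3/2})$ otherwise. So $R_1b_1=O(\Delta)$ too. Therefore the last term of \eqref{eq:resolvent} and all terms containing $b_3$ are $O(\Delta^2)$.

Only $\ip{b_2}{R_1b_1}_\ot$ is left. Pair \eqref{eq:pair}, placed in slots $j,k$, with $\prod_{l\in S}(B_{x'})_{[l]}v_{[i]}$. Since $\ip1{B_{x'}1}=0$, the result vanishes unless $S\subset\{i,j,k\}$. If $i\notin\{j,k\}$, it vanishes unless $S=\{i,j,k\}$, and then it is $O(y^3)$. If, say, $i=j$, then $S=\{j,k\}$, and the result is
\[ \sum_m\ip{a_{D-m}k_x}{B_{x'}v}\,\ip{(ak_x)^{=m}}{(ak_{x'})^{=m}}=O(\tau y) \]
by Cauchy--Schwarz.
\end{proof}

\subsection{Halving the degree}
Fix $r$ such that all entries of $M^r$ are positive.

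\begin{lemma}\label{lem:halve}
There is a sequence $\omega_t\to0$ such that for all $t,D\ge1$ and $h\ge r$,
\[ \eps_{h+t}(D)\le\omega_t+C_t\,\eps_{h-r}(D/2). \]
If $\theta<1$, the term $\omega_t$ can be replaced by $\omega_t\,\eps_h(D)$.
\end{lemma}
\begin{proof}
Put $\bar\eps=\eps_{h-r}(D/2)\ge\eps_h(D/2)$. By enlarging $C_t$, we may assume that $\bar\eps$ is as small as we like in terms of $t$. At depth $h$, split $V_D=V^\lo\oplus V^\hi$ orthogonally, with $V^\lo=V_{D/2}$. Let $K_x:V^\hi\to V^\lo$ be the off-diagonal block of $\Gamma_x$. Then $\sum_x\pi_xK_x=0$ and $\|K_x\|_{\rm op}\le C\eps_h(D)$.

\emph{Step 1.} We show that for some constant $\delta\in(0,1)$,
\begin{equation}\label{eq:gap}
\sum_x\pi_xK_x^*K_x\preceq(1-\delta/2)I .
\end{equation}
From any root label, all paths of length $r$ can follow one common trajectory that ends at state $1$. So, given any root label, all vertices at depth $r$ have label $1$ with probability at least some $\delta>0$. Let $Q$ be the law of the leaves given this event. Apply \eqref{eq:tensor} to the cut at depth $r$. It shows that for $g\in V^\lo$, both $\E_Qg^2$ and $\E[g^2\mid X_\rho=x]$ equal $(1+O(\bar\eps))\|g\|^2$.

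Take $u\in V^\hi$, and put $g_x=K_xu$ and $s^2=\sum_x\pi_x\|g_x\|^2$. Let $Y=g_{X_\rho}(X_L)$ and $\bar Y=\E[Y\mid X_L]$. Then
\[ s^2=\sum_x\pi_x\ip{g_x}{\Gamma_xu}=\E[Yu]=\E[\bar Yu]\le\|\bar Y\|\,\|u\| . \]
Since $\sum_x\pi_xg_x=0$,
\[ \E(Y-\bar Y)^2\ge\delta\sum_x\pi_x\E_Q(g_x-\bar Y)^2\ge\delta\sum_x\pi_x\E_Qg_x^2\ge\delta(1-C\bar\eps)s^2 . \]
Also $\E Y^2\le(1+C\bar\eps)s^2$. So $\|\bar Y\|^2\le(1-\delta/2)s^2$, and \eqref{eq:gap} follows.

\emph{Step 2.} Let $f$ have degree at most $D$ at depth $h+t$, with $\|f\|=1$. In each summand of $U_D$, at most one slot lies in $V^\hi$. So we can write $f=f_0+\sum_{j=1}^nf_j$, $\ot$-orthogonally, where $f_0\in(V^\lo)^{\ot n}$, and $f_j$ has $V^\hi$ in slot $j$ and $V^\lo$ elsewhere. Define
\[ g_j(x)=(K_x)_{[j]}f_j,\qquad m_j(x)=\ip{f_j}{(\Gamma_x)_{[j]}f_j}_\ot-\|g_j(x)\|_\ot^2,\qquad Z=\sum_jg_j(\sigma_j). \]
Thus $Z$ is a mean-zero random vector in $(V^\lo)^{\ot n}$. The block of $\Gamma_x$ on $V^\lo$ is $I+O(\bar\eps)$. Replacing this block by $I$ in \eqref{eq:tensor} gives
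\begin{equation}\label{eq:square}
\E[f^2\mid\sigma]=\|f_0+Z\|_\ot^2+\sum_jm_j(\sigma_j)+O_t(\bar\eps)\|f\|_\ot^2 .
\end{equation}
By \eqref{eq:gap}, $\E m_j(\sigma_j)\ge(\delta/2)\|f_j\|_\ot^2$. Put $\zeta^2=\E\|Z\|_\ot^2$. Taking expectations in \eqref{eq:square} gives $1\ge\zeta^2+(\delta/4)\|f\|_\ot^2$. So $\zeta\le1$ and $\|f\|_\ot\le C$, with $C$ independent of $t$.

\emph{Step 3.} Multiply \eqref{eq:square} by $\chi(X_\rho)$, where $|\chi|\le1$, and take expectations. By the Markov property, the left side becomes $\E[\chi(X_\rho)f^2]$. In an orthonormal basis, every coordinate of $Z$ has degree one in $\sigma$. Hence
\[ \|\E[\chi(X_\rho)Z]\|_\ot\le\eps_t(1)\zeta,\qquad\big|\E[\chi(X_\rho)\|Z\|_\ot^2]\big|\le\eps_t(1)\zeta^2 . \]
Moreover $m_j=(1+O(\eps_h(D)))\|f_j\|_\ot^2$, so
\[ |\E[\chi(X_\rho)m_j(\sigma_j)]|=|\ip{(M^*)^t\chi}{m_j}_\pi|\le C\mu^t\eps_h(D)\|f_j\|_\ot^2 . \]
Altogether,
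\[ |\E[\chi(X_\rho)f^2]|\le C\eps_t(1)\zeta+C\mu^t\eps_h(D)+C_t\bar\eps . \]
This proves the first claim with $\omega_t=C(\eps_t(1)+\mu^t)$, which tends to zero by Lemma~\ref{lem:linear}.

If the vertices $j,k$ of the cut meet $s$ levels up, then
\[ |\E\ip{g_j(\sigma_j)}{g_k(\sigma_k)}_\ot|\le C\mu^{2s}\eps_h(D)^2\|f_j\|_\ot\|f_k\|_\ot . \]
Each $j$ has at most $d^s$ such partners. When $\theta<1$ we have $\sum_s(d\mu^2)^s<\infty$, so $\zeta\le C\eps_h(D)$. This proves the second claim.
\end{proof}

\subsection{Below the threshold}
\begin{theorem}\label{thm:below}
If $0<\theta<1$, then $\Corr_{\le D}(\ell)\le D^C\Corr_{\le1}(\ell)$ for all $D,\ell\ge1$.
\end{theorem}
\begin{proof}
Fix $t$ with $\omega_t\le1/4$, and put $T=t+r$. Lemma~\ref{lem:halve} and monotonicity give
\[ \eps_{(k+1)T}(D)\le\tfrac14\eps_{kT}(D)+C_t\,\eps_{kT}(D/2). \]
Taking $C_t\ge1$, we get $\eps_{kT}(2^j)\le C(4C_t)^j2^{-k}$ by induction. So for any small constant $\delta>0$ there is $h_0=O(\log2D)$ such that $\eps_h(D)\le\delta$ for all $h\ge h_0$.

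From depth $h_0$ on, Lemma~\ref{lem:step} applies. Its first bound gives $y_{h_0+s}(D)\le\theta_1^s$, where $\theta_1=(\sqrt d\mu+C\delta)^2$. For small $\delta$ we have $\theta_1<\sqrt\theta$. Let $p(s)=\|\tilde M^s\|$. By the Jordan normal form, $p(s)\asymp(s+1)^m\theta^{s/2}$ for some integer $m\ge0$. Iterating $\|a'\varphi\|\le\|a(\sqrt dM^*\varphi)\|+Cy|\varphi|$ yields
\[ \sqrt{y_{h_0+s}(D)}\le Cp(s)+C\sum_{i<s}p(s-1-i)\,\theta_1^i\le Cp(s)\le C\theta^{-h_0/2}p(h_0+s). \]
The resulting bound $\sqrt{y_\ell(D)}\le C\theta^{-h_0/2}p(\ell)$ holds trivially for $\ell<h_0$ as well. Finally $\theta^{-h_0/2}\le(2D)^C$, and $p(\ell)\asymp\Corr_{\le1}(\ell)$ by Lemma~\ref{lem:linear}. For $D\ge2$ all constants can be absorbed into $D^C$, and for $D=1$ there is nothing to prove.
\end{proof}

\subsection{At the threshold}
\begin{lemma}\label{lem:relax}
Let $\theta=1$ and let $M$ be semisimple. There is $\eps_*>0$ such that if $\eps_h(D)\le\eps_*$, then for all $s\ge1$,
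\[ \text{(i)}\ \ y_{h+s}(D)\le C\big(y_h(D/2)+1/s\big),\qquad\text{(ii)}\ \ \eps_{h+s}(D)\le CD\sqrt{y_h(D)+1/s}. \]
\end{lemma}
\begin{proof}
Here $d\mu^2=1$. The hypothesis persists at all larger depths, so Lemma~\ref{lem:step} applies at each of them.

(i) Put $y_\lo=y_h(D/2)$, and consider \eqref{eq:second} at any depth at least $h$. We have $d\|v\|^2\le y$. Since $\sum_x\pi_x\varphi(x)\ip{ak_x}v=\|v\|^2$, the subtracted term is at least $c\|v\|^4$. The third term is at most $Cy\,y_\lo$, because $i+j\le D$ forces $\min(i,j)\le D/2$. The map $u\mapsto u-cu^2$ is increasing near zero, so
\[ y'\le y-cy^2+C\big(y\,y_\lo+y^{3/2}w+yw^2+y^3\big)\le y-\tfrac c2y^2+Cy_\lo^2+Cyw^2 . \]
By \eqref{eq:first}, $w'^2\le\frac34w^2+Cy^2$. Put $\Phi=y+\alpha w^2$, so that $\Phi\asymp y$. Choosing first $\alpha>0$ and then $\eps_*$ small, we obtain
\[ \Phi'\le\Phi-c\Phi^2+Cy_\lo^2 . \]
If $c\Phi^2\le2Cy_\lo^2$ at some depth in $[h,h+s]$, then (i) follows because $y$ is nonincreasing. Otherwise $1/\Phi$ grows by at least $c/2$ at each step, and (i) follows again.

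(ii) Let $\mathcal N$ act on $V^{=i}$ as multiplication by $i$, so that $\ip f{\mathcal Nf}=\sum_{i\ge0}\mathrm{dist}(f,V_i)^2$. Let $A^0_\chi$ be the compression of $A_\chi$ to the mean-zero functions, extended by zero on constants. For $|\chi|\le1$ we have $\|A_\chi-A^0_\chi\|_{\rm op}\le\sqrt y$. Let $\xi$ be the least number with $\pm A^0_\chi\preceq\xi\mathcal N$ for all such $\chi$. Then $\xi\le\eps\le D\xi+\sqrt y$.

Replacing every $A$ by $A^0$ in \eqref{eq:G} changes $G_\chi$ by $O(\sqrt y)$. In each product in $R_\chi$, single out one slot $j$. The other factors form a self-adjoint operator of norm $O(\eps)$. Diagonalizing it shows that the product lies between $\pm C\eps\xi\mathcal N_{[j]}$. Hence for $f\in U_D$,
\[ |\ip f{G_\chi f}_\ot|\le(\mu+C\eps)\,\xi\sum_j\ip f{\mathcal N_{[j]}f}_\ot+C\sqrt y\,\|f\|_\ot^2 . \]
The two norms on $U_D$ agree up to a factor $1+O(\eps)$. Therefore
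\[ \sum_j\ip f{\mathcal N_{[j]}f}_\ot=\sum_{i\ge0}\mathrm{dist}_\ot(f,U_i)^2\le(1+C\eps)\ip f{\mathcal N'f}. \]
If $\E f=0$, then also $\|f\|_\ot^2\le2\|f\|^2\le2\ip f{\mathcal N'f}$. For small $\eps_*$ this gives $\xi'\le\frac78\xi+C\sqrt y$. After $s$ steps, $\xi\le C(7/8)^s+C\sqrt{y_h(D)}$, which implies (ii).
\end{proof}

\begin{theorem}\label{thm:at}
Let $\theta=1$. Then $\Corr_{\le D}(\ell)\to0$ for every fixed $D$. If $M$ is semisimple, then $\Corr_{\le D}(\ell)\le D^C\Corr_{\le1}(\ell)$ for all $D,\ell\ge1$.
\end{theorem}
\begin{proof}
If $\eps_h(D/2)\to0$, then Lemma~\ref{lem:halve} gives $\lim_h\eps_h(D)\le\omega_t$ for every $t$. The first claim follows by induction on $D$.

For the second, we may take $D=2^k$. Fix $t$ with $\omega_t\le\eps_*/2$, and put $\eps_{**}=\eps_*/(2C_t)$. Choose a large constant $C_1$, and then a large constant $C_2\ge t+r$. Let $s\ge C_2^{k+1}$ and $T=2s+t+r$. We claim that for $0\le j\le k$,
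\[ y_{(j+1)T}(2^j)\le C_1^{j+1}/s,\qquad\eps_{(j+1)T}(2^j)\le\eps_{**} . \]
Start at depth $jT$, where the corresponding bounds hold for half the degree (trivially so when $j=0$). After $t+r$ levels, Lemma~\ref{lem:halve} gives $\eps(2^j)\le\eps_*$. After $s$ more levels, Lemma~\ref{lem:relax}(i) gives $y(2^j)\le C(C_1^j+1)/s\le C_1^{j+1}/s$. After another $s$ levels, Lemma~\ref{lem:relax}(ii) gives $\eps(2^j)\le C2^j(2C_1^{j+1}/s)^{1/2}\le\eps_{**}$. This proves the claim.

Now take $s=\lfloor\ell/(3k+3)\rfloor$. If $s\ge C_2^{k+1}$, then $(k+1)T\le\ell$, and the claim gives $y_\ell(D)\le(2D)^C/\ell$. Otherwise $\ell\le(2D)^C$, and the same bound is trivial. Since $\Corr_{\le1}(\ell)^2\asymp1/\ell$, we conclude as in Theorem~\ref{thm:below}.
\end{proof}

\section{Potts and Binary Channels: Upper and Lower Bounds}\label{sec:potts}
Let $M$ be as in \eqref{eq:cases}, with $\theta=1-\eta\in[0.9,1]$. Then $M^*=\lambda I$ on $H$, so $\mu=\lambda$, $|\cdot|=\|\cdot\|_\pi$ and $y_h(D)=\Corr_{\le D}(h)^2$. All entries of $M$ are at least $\frac14\min_x\pi_x$. So \eqref{eq:coercive} holds at every depth and degree, and the constants in Lemma~\ref{lem:step} are uniform in $\lambda$. \emph{From now on, constants depend only on $d$ and $\pi$.}

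Put $u_h=1/y_h(1)$. By \eqref{eq:linear}, $u_h=\theta^{-h}\big(1+(1-1/d)\sum_{s=1}^h\theta^s\big)$. In particular,
\begin{equation}\label{eq:u}
u_0=1,\qquad u_h\ge h/2,\qquad u_h\le\theta u_{h+1}\le u_h+1 .
\end{equation}

\subsection{A recursion in depth and degree}
For nondecreasing $F,F'$ on $\{0,\dots,D\}$ that vanish at $0$, define
\[ F\star F':=\sum_{\substack{i,j\ge1\\ i+j\le D}}\big(F(i)-F(i-1)\big)\big(F'(j)-F'(j-1)\big)=\sum_{i=1}^D\big(F(i)-F(i-1)\big)F'(D-i). \]
This is symmetric, and by the second expression it is monotone in each argument.

\begin{lemma}\label{lem:rec}
Let $\kappa=d(d-1)\lambda^4\in[0.4,\theta]$. For all $h\ge0$ and $D,t\ge1$, writing $y=y_h(D)$,
\begin{align}
y_{h+1}(D)&\ge\theta y/(1+y),\label{eq:crudelower}\\
y_{h+1}(D)&=\theta y-\kappa y^2+\kappa\gamma\,(y_h\star y_h)+O(y^3),\label{eq:rec}\\
\sqrt{y_{h+t}(D)}&\le\sqrt{2/t}+C_t\sqrt{y_h(D/2)}.\label{eq:crudeupper}
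\end{align}
\end{lemma}
\begin{proof}
We have $\ip{a_i\varphi}{a_i\psi}=y_h(i)\ip\varphi\psi_\pi$. For $q=2$ this holds because $\dim H=1$. For uniform $\pi$ it holds because the left side is invariant under permutations of the states. Also $k_x=\lambda e_x$, $\ip{e_x}\varphi_\pi=\varphi(x)$ and $\ip{e_x}{e_{x'}}_\pi=\mathbf 1(x=x')/\pi_x-1$.

Let $\|\varphi\|_\pi=1$. The first two terms of \eqref{eq:second} are then $\theta y$ and $-\kappa y^2$. The third is $\frac\kappa2(y_h\star y_h)$ times
\[ \sum_{x,x'}\pi_x\pi_{x'}\varphi(x)\varphi(x')\ip{e_x}{e_{x'}}_\pi^2=\sum_x\varphi(x)^2-2=2\gamma . \]
The polynomial $v^\oplus$ has covariance $\theta y$ with $\varphi(X_\rho)$, and second moment $\theta y+\kappa y^2$. This gives \eqref{eq:crudelower}.

For \eqref{eq:rec}, it now suffices to show that $w\le Ky$ and $\tau\le K'y^2$ for large constants $K$ and $K'$. We use induction on $h$. At $h=0$ we have $y=1$, and $w,\tau$ are always bounded. If $y\ge0.01$, then $y'\ge0.008$ by \eqref{eq:crudelower}, so the step is trivial. If $y<0.01$, then $y'\ge0.89y$ and $y'^2\ge0.79y^2$. Both $\sqrt d\lambda^2$ and $d\lambda^3$ are below $0.71$. So \eqref{eq:first} gives $w'\le(0.71K+C)y$ and $\tau'\le(0.71K'+C(K+1))y^2$. This closes the induction if $K$, and then $K'$, are large.

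For \eqref{eq:crudeupper}, let $f$ have degree at most $D$ at depth $h+t$, with $\|f\|=1$. The law of $\sigma$ has density between $1/C_t$ and $C_t$ with respect to $\pi^{\ot n}$, so $\|f\|_\ot\le C_t$. We have $\E[f\mid\sigma]=T^{\ot n}f$, where $Tg=\E[g\mid X_\rho]$ on $V_D$. The map $T$ is a contraction, and its norm on $V_{D/2}\ominus V_0$ is $\sqrt{y_h(D/2)}$.

Split each slot into $V_0$, $V_{D/2}\ominus V_0$ and $V_D\ominus V_{D/2}$. This splits $f$ into at most $3^n$ components. Any component with two or more nonconstant slots has a slot of the middle kind. Hence $\E[f\mid\sigma]=F_1+F_2$, where $F_1$ has degree at most one in $\sigma$ and $\|F_2\|\le C_t\sqrt{y_h(D/2)}$. So $\E[\varphi(X_\rho)f]\le\sqrt{y_t(1)}\,(1+\|F_2\|)+\|F_2\|$, and \eqref{eq:u} finishes the proof.
\end{proof}

Let $U,U'$ be independent, with distribution function $x^s$ on $[0,1]$, and put
\[ J(s):=\Pr(U+U'\le1)=\E(1-U)^s=\Gamma(s+1)^2/\Gamma(2s+1). \]
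The digamma function is increasing, so $J'<0$ on $(0,\infty)$. By definition $\gamma J(\beta)=1$. Put $\nu=\min(1,\beta/2)$.

\begin{lemma}\label{lem:conv}
Let $s\in[\beta/2,2\beta]$ and $\delta\in[0,1]$. Let $W$ be nondecreasing on $\{0,\dots,D\}$, with $W(0)=0$ and $W(D)=1$.
\begin{enumerate}
\item[(i)] If $W(i)\le(i/D)^s(1-\delta\mathbf 1_{i\le D/2})$ for all $i$, then $W\star W\le J(s)-c\delta$.
\item[(ii)] If $W(i)\ge(i/D)^s(1+\delta\mathbf 1_{i\le D/2})$ for all $i$, then $W\star W\ge J(s)+c\delta-CD^{-\nu}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y$ be independent of $U$, with distribution function $F(x)=W(\lfloor Dx\rfloor)$ on $[0,1]$. Then $W\star W=\E F(1-Y)$, and $\E(1-Y)^s=\Pr(U+Y\le1)=\E F(1-U)$. In case (i), $F(x)\le x^s(1-\delta\mathbf 1_{x\le1/2})$, so
\[ W\star W\le\E(1-Y)^s=\E F(1-U)\le J(s)-\delta\,\E[(1-U)^s;\,U\ge1/2]. \]
In case (ii), $F(x)\ge x^s(1+\delta\mathbf 1_{x\le1/2})-CD^{-\nu}$, since $x^s$ is $\nu$-H\"older on $[0,1]$. The same two steps apply with the inequalities reversed.
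\end{proof}

\subsection{Failure below the critical degree}
\begin{theorem}\label{thm:upper}
For $\eta\le\eta_0$ and all $h\ge0$, $D\ge1$, we have $y_h(D)\le CD^{\beta+C\eta}y_h(1)$.
\end{theorem}
\begin{proof}
We choose large constants $z_0,t,K,C_1,C_2$ in this order, with $K\ge z_0\ge3$, and then a small $\eta_0$. The generic constants $c,C$ in the induction do not depend on these choices. Put
\[ s=\beta+C_1\eta\le2\beta,\qquad g(D)=C_2D^s\exp(-D^{-\beta})\ge1,\qquad v_h(D)=u_h/g(D). \]
We claim that
\begin{equation}\label{eq:barrier1}
1/y_h(D)\ge v_h(D)-K .
\end{equation}
Since $1/y_h(D)\ge1$, this implies $y_h(D)\le(K+1)g(D)/u_h$, which is the theorem.

The claim is clear for $h=0$ and for $D=1$. Let $D\ge2$, and assume the claim for all degrees at all depths up to $h$. Put $z=v_h(D)-K$. By \eqref{eq:u},
\begin{equation}\label{eq:target}
\theta\,(v_{h+1}(D)-K)\le z+1/g(D)+\eta K .
\end{equation}

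\emph{Case $z\ge z_0$.} Put $W(0)=0$ and $W(i)=z/(v_h(i)-K)$ for $1\le i\le D$. Then $W$ is increasing, $W(D)=1$, and $y_h\le W/z$. With $R=g(D)/g(i)$,
\[ W(i)=\frac{R^{-1}}{1+(1-R^{-1})K/z},\qquad R^{-1}=(i/D)^s\exp(D^{-\beta}-i^{-\beta}). \]
Since $K/z\ge z_0/z$ and $z_0/z\le1$, Lemma~\ref{lem:conv}(i) applies with $\delta=c(D^{-\beta}+z_0/z)$. It gives
\[ \gamma\,W\star W\le1-c\,(C_1\eta+D^{-\beta}+z_0/z). \]
For large $z_0$, the function $\theta y-\kappa y^2+Cy^3$ is increasing on $[0,1/z_0]$. Also for large $z_0$, the term $z_0/z$ above absorbs the cubic error in \eqref{eq:rec}. Therefore
\[ y_{h+1}(D)\le\frac\theta z-\frac{\kappa(1-\gamma\,W\star W)}{z^2}+\frac C{z^3}\le\frac\theta z\Big(1-\frac\Delta z\Big),\qquad\Delta:=c\,(C_1\eta+D^{-\beta}). \]
So $\theta/y_{h+1}(D)\ge z+\Delta$. For large $C_1,C_2$ we have $\Delta\ge\eta K+1/g(D)$. Then \eqref{eq:target} gives \eqref{eq:barrier1} at depth $h+1$.

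\emph{Case $z<z_0$.} Take $\eta_0\le1/K$. By \eqref{eq:target}, $v_{h+1}(D)-K\le2z_0$. So it suffices to prove $y_{h+1}(D)\le1/(2z_0)$, and we may assume $v_{h+1}(D)>K$.

Take $t\ge16z_0$, and take $\eta_0$ so small that $\theta^t\ge2^{-\beta/2}$. By \eqref{eq:u}, $u_{h'}\le2^{\beta/2}(1+t)$ for $h'\le t$. As $u_{h+1}>K$, we have $h+1>t$ when $K$ is large. Again by \eqref{eq:u}, $v_{h+1-t}(D)\ge\theta^tK-t$. Since $g(D/2)\le2^{-\beta}g(D)$, the induction hypothesis gives
\[ 1/y_{h+1-t}(D/2)\ge(2^{\beta/2}-1)K-2^\beta t\ge8z_0C_t^2 \]
for large $K$. Now \eqref{eq:crudeupper} gives $\sqrt{y_{h+1}(D)}\le2/\sqrt{8z_0}$, as required.
\end{proof}

\subsection{Success above the critical degree}
\begin{theorem}\label{thm:lower}
For $\eta\le\eta_0$ and all $h\ge0$, $D\ge1$, we have $y_h(D)\ge c\min\{1,D^{\beta-C\eta}y_h(1)\}$.
\end{theorem}
\begin{proof}
We choose large constants $\Lambda,K,C_1$ in this order, and then a small $\eta_0$. Again the generic constants in the induction do not depend on these choices. Put $D_0=\Lambda^{1/\nu}$ and
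\[ s=\beta-C_1\eta\ge\beta/2,\qquad g(D)=\frac{D^s\exp(\Lambda D^{-\nu})}{D_0^\beta e^{\Lambda}},\qquad v_h(D)=u_h/g(D). \]
The theorem follows from the claim
\begin{equation}\label{eq:barrier2}
1/y_h(D)\le v_h(D)+K .
\end{equation}
The claim holds for $h=0$. It also holds for $D\le D_0$, because then $g(D)\le1$ and $y_h(D)\ge y_h(1)$. Let $D>D_0$, assume the claim at depth $h$ for all degrees, and put $z=v_h(D)+K$.

If $y_h(D)\ge2/z$, then \eqref{eq:crudelower} gives $1/y_{h+1}(D)\le(z/2+1)/\theta\le z\le v_{h+1}(D)+K$.

Otherwise $1/z\le y_h(D)<2/z$. Put $W=\min(1,zy_h)$, so that $W(D)=1$ and $y_h\ge W/z$. For $1\le i\le D$, the induction hypothesis gives $W(i)\ge\min\{1,z/(v_h(i)+K)\}$, and
\[ \Big(\frac iD\Big)^s\,\frac{v_h(i)+K}z=\frac{v_h(D)}z\exp\big(-\Lambda(i^{-\nu}-D^{-\nu})\big)+\frac Kz\Big(\frac iD\Big)^s . \]
The right side is a convex combination of two numbers that are at most $1$. Since $\Lambda D^{-\nu}\le1$, for $i\le D/2$ it is at most $1-\delta$, where $\delta=c(\Lambda D^{-\nu}+K/z)$. Take $c$ small enough that $\delta\le\min(1,2^{\beta/2}-1)$. Then $(1+\delta)(i/D)^s\le1$ for $i\le D/2$, so Lemma~\ref{lem:conv}(ii) applies. For large $\Lambda$ its error term is absorbed, and we get
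\[ \gamma\,W\star W\ge1+c\,(C_1\eta+K/z). \]
For large $K$, the function $\theta y-\kappa y^2-Cy^3$ is increasing on $[0,2/K]$, and the term $K/z$ absorbs the cubic error in \eqref{eq:rec}. So, with $C_1$ large in terms of $K$,
\[ y_{h+1}(D)\ge\frac\theta z+\frac{\kappa(\gamma\,W\star W-1)}{z^2}-\frac C{z^3}\ge\frac\theta z\Big(1+\frac{2K\eta}z\Big). \]
Since $2K\eta/z\le1$, it follows that
\[ \theta/y_{h+1}(D)\le z-K\eta=v_h(D)+\theta K\le\theta\,(v_{h+1}(D)+K), \]
where the last step uses \eqref{eq:u}. This is \eqref{eq:barrier2} at depth $h+1$.
\end{proof}

\end{document}
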